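\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue,urlcolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nd}{\operatorname{nd}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\ii}{\textup{i}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\ii\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
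\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Vanishing theorems for nef currents]{Vanishing theorems for nef currents on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a vanishing theorem for higher direct images on compact K\"ahler manifolds in terms of the numerical dimension of a nef current, a notion which includes both closed positive currents and smooth representatives of nef classes. In particular, $H^p(X,K_X\otimes L)=0$ for every nef line bundle $L$ on a compact K\"ahler manifold $X$ and every $p>\dim X-\nd(L)$, as conjectured by Demailly and Peternell. We also obtain versions for pseudo-effective classes and for singular spaces.
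\end{abstract}

\maketitle

\section{Introduction}

Much of the classification theory of complex varieties rests on the vanishing theorems of Kodaira, Kawamata--Viehweg, Nadel and Koll\'ar. When the positivity of a line bundle degenerates, vanishing survives in a range of degrees governed by the numerical dimension. On a projective manifold one proves this by cutting with hyperplanes. This method is not available on a general compact K\"ahler manifold.

We first fix some notation. Manifolds are connected. A singular Hermitian metric on a line bundle $L$ is written locally as $h=e^{-\psi}$, and $\psi$ is always assumed quasi-plurisubharmonic (quasi-psh). Its curvature is $\ii\Theta_{L,h}=\ddbar\psi$. The multiplier ideal $\cI(h)=\cI(\psi)$ consists of the holomorphic germs $f$ with $|f|^2e^{-\psi}\in L^1_\loc$. The factor $2\pi$ is absorbed into Chern classes and currents of integration. The numerical dimension of a nef class $\alpha$ is $\nd(\alpha)=\max\{l:\alpha^l\neq0\}$.

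\begin{theorem}[\cite{Kaw82,Vie82}]
If $L$ is a nef line bundle on a projective manifold $X$ of dimension $n$, then $H^p(X,K_X\otimes L)=0$ for $p\geq n-\nd(L)+1$.
\end{theorem}

Demailly and Peternell expected projectivity to be unnecessary.

\begin{conjecture}[{\cite[Introduction]{DP03}}]\label{conj}
If $L$ is a nef line bundle on a compact K\"ahler manifold $X$ of dimension $n$, then $H^p(X,K_X\otimes L)=0$ for $p\geq n-\nd(L)+1$.
\end{conjecture}

They proved it in degrees $p\geq n-1$. Other special cases were obtained by Cao \cite{Cao12}, under a fibration hypothesis, and by J.~Wu \cite{WuJ22}, under an abundance hypothesis. For recent asymptotic estimates on the cohomology of powers of $L$, see \cite{Qin26,CSWZ26}.

Cao introduced a numerical dimension for closed positive currents. Together with the strong openness theorem of Guan and Zhou, his work gives the following result.

\begin{theorem}[\cite{Cao14,GZ15}]\label{thm:Cao}
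If $\ii\Theta_{L,h}\geq0$ on a compact K\"ahler manifold $X$ of dimension $n$, then $H^p(X,K_X\otimes L\otimes\cI(h))=0$ for $p\geq n-\nd(\ii\Theta_{L,h})+1$.
\end{theorem}

This does not imply Conjecture~\ref{conj}. In \cite[Example 1.7]{DPS94} there is a nef line bundle $L=\cO(C)$ on a ruled surface with $\nd(L)=1$, whose only positive current is $[C]$. This current has numerical dimension $0$, and its multiplier ideal is $\cO(-C)$. In terms of the numerical dimension of the class, what is known is that the map $H^p(X,K_X\otimes L\otimes\cI(h))\to H^p(X,K_X\otimes L)$ is zero in the expected range \cite{DP03,WuX20}.

Koll\'ar's vanishing theorem \cite{Kol86} concerns higher direct images. It was extended analytically by Ohsawa \cite{Ohs84}, Matsumura \cite{Mat16}, Fujino--Matsumura \cite{FM21} and Qing--Zhou. Meng, Qing and Zhou combined it with Theorem~\ref{thm:Cao}.

\begin{theorem}[{\cite[Theorems 1.8 and 1.9]{MQZ26}}]\label{thm:MQZ}
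Let $\pi:X\to Y$ be a surjective holomorphic map of compact K\"ahler manifolds, $m=\dim Y$, and suppose $\ii\Theta_{L,h}\geq\pi^*S$. Then
$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for }p\geq m-\nd(S)+1,\ q\geq0,$$
in each of the following cases:
\begin{itemize}
\item[(1)] $S$ is a closed positive $(1,1)$-current;
\item[(2)] $Y$ is projective and $S$ is a smooth form in a nef class.
\end{itemize}
\end{theorem}

One may ask whether (2) holds without projectivity, and whether (1) and (2) are cases of one statement. We answer both questions. We call a current $S$ \emph{nef} if it can be approximated, with arbitrarily small change of singularities, by currents with analytic singularities and arbitrarily small negative part (Definition~\ref{def:nef}). Closed positive currents, smooth forms in nef classes, and their sums are nef. The numerical dimension $\nd(S)$ that we attach to them is at least the one in Theorem~\ref{thm:MQZ}.

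\begin{theorem}[=Theorem \ref{A'}]\label{A}
Let $\pi:X\to Y$ be a surjective holomorphic map of compact K\"ahler manifolds, $m=\dim Y$, and let $S$ be a nef current on $Y$. If $(L,h)$ is a singular Hermitian line bundle on $X$ with $\ii\Theta_{L,h}\geq\pi^*S$, then
$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for }p\geq m-\nd(S)+1,\ q\geq0.$$
\end{theorem}

Taking $S$ smooth, we obtain the following.

\begin{theorem}[=Theorem \ref{B'}]\label{B}
Let $\pi:X\to Y$ be as above and $\alpha$ a nef class on $Y$. Suppose that $c_1(L)-\pi^*\alpha$ contains a positive current $\theta+\ddbar\psi$, with $\theta$ smooth. Then
$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(\psi)))=0\quad\text{for }p\geq m-\nd(\alpha)+1,\ q\geq0.$$
In particular, Conjecture~\ref{conj} is true.
\end{theorem}

Every pseudo-effective class $\alpha=\{a\}$ on $Y$ contains a nef current whose numerical dimension is that of the class. To state the resulting theorem, fix a K\"ahler form $\omega_Y$ and put
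\begin{gather*}
V_\eps=\sup\{v\leq0: a+\eps\omega_Y+\ddbar v\geq0\},\\
\cJ(\psi,\alpha)=\bigcup_{s>0}\bigcap_{\eps>0}\cI(\psi+(1+s)\pi^*V_\eps).
\end{gather*}

\begin{theorem}[=Theorem \ref{C'}]\label{C}
In Theorem~\ref{B}, assume only that $\alpha$ is pseudo-effective. Then $\cJ(\psi,\alpha)$ is coherent and
$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cJ(\psi,\alpha)))=0\quad\text{for }p\geq m-\nd(\alpha)+1,\ q\geq0.$$
\end{theorem}

For $X=Y$ and $\alpha=c_1(L)$, the ideal $\cJ(0,\alpha)$ is the analytic form of the diminished multiplier ideal of Hacon and Lehmann \cite{Hac04,Leh14}. It is trivial if $L$ is nef, and it contains $\cI(h)$ whenever $\ii\Theta_{L,h}\geq0$. So the zero map mentioned after Theorem~\ref{thm:Cao} factors through a group which itself vanishes.

Finally, as in Koll\'ar's theorem, the base may be singular.

\begin{theorem}[=Theorem \ref{D'}]\label{D}
Let $\pi:X\to Y$ be a holomorphic surjection from a compact manifold in the Fujiki class onto a reduced complex space of dimension $m$. Let $\mu:Y'\to Y$ be a modification with $Y'$ a K\"ahler manifold, and $S$ a current on $Y$ with local quasi-psh potentials such that $\mu^*S$ is nef. If $\ii\Theta_{L,h}\geq\pi^*S$, then
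$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for }p\geq m-\nd(\mu^*S)+1,\ q\geq0.$$
\end{theorem}

This yields the vanishing theorem for compact K\"ahler klt pairs (Corollary~\ref{cor:klt}). The range of $p$ in these theorems is sharp. Moreover the nef class has to come from the base: Theorem~\ref{B} fails if $c_1(L)-\pi^*\alpha$ is only assumed nef (Remark~\ref{rem:sharp}). We do not treat noncompact bases.

Let us describe the proof. In \cite{DP03,Cao14,MQZ26} one solves Monge--Amp\`ere equations with a fixed volume form. The solutions may converge to a potential with a smaller multiplier ideal, and this is the obstacle in the nef case. For Bogomolov type theorems, which concern holomorphic sections, one can instead put the norm of the section into the equation; see \cite{Mou98,Bou02,LMPQZ26}. In higher degree the harmonic representative depends on the unknown potential. We therefore maximize one functional over the potential and the representative together. A third variable, which dilates the base, detects the Leray filtration. A Moser--Trudinger inequality, whose slope stays uniform as the K\"ahler class degenerates, bounds the functional from above. Almost maximizers then solve the coupled problem well enough for the Bochner inequality to apply, and no limit of potentials is ever taken.

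Section~\ref{sec:pre} collects preliminary material. Section~\ref{sec:morse} contains the main estimate, which already proves Conjecture~\ref{conj} (Remark~\ref{rem:conj}). Theorems~\ref{A}, \ref{B} and \ref{C} are proved in Section~\ref{sec:KV}, and Theorem~\ref{D} in Section~\ref{sec:sing}.

\section{Preliminaries}\label{sec:pre}

Throughout, $n=\dim X$, $m=\dim Y$ and $\cF(h)=K_X\otimes L\otimes\cI(h)$.

\subsection{$L^2$ theory}

Let $\cL^k$ be the sheaf of $L$-valued $(n,k)$-forms $f$ such that $f$ and $\dbar f$ are locally $L^2$ for $h$. Let $\cA^k\subset\cL^k$ be the product of $\cI(h)$ with the sheaf of smooth $L$-valued $(n,k)$-forms. Both $\cL^\bullet$ and $\cA^\bullet$ are fine resolutions of $\cF(h)$. This follows from H\"ormander's estimates for the first, and from the flatness of $\mathcal C^\infty$ over $\cO$ \cite{Mal66} for the second.

On spaces of $L^2$ forms, $\dbar$ denotes the maximal closed operator. We use two standard facts.
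\begin{itemize}
\item[(F1)] If $\omega'\geq\omega$, then $|f|^2_{\omega'}dV_{\omega'}\leq|f|^2_\omega dV_\omega$ for $(n,k)$-forms $f$.
\item[(F2)] If $\Omega$ is holomorphically convex (for instance compact), an $L^2$ form in the closure of $\Img\dbar$ has zero class in $H^k(\Omega,\cF(h))$. Indeed, this group is Hausdorff \cite{Pri71}, and the class depends continuously on the form; see \cite{CDM17,Mat22}.
\end{itemize}

\begin{lemma}[{\cite[Proposition 3.12]{Dem16}}]\label{lem:solve}
Let $(\Omega,\omega)$ be a K\"ahler manifold which admits a complete K\"ahler metric. Let $h$ be smooth, $k\geq1$, $M>0$, and assume $\ii\Theta_{L,h}+\frac Mk\omega>0$. Every $\dbar$-closed $L^2$ form $f$ of type $(n,k)$ can be written as $f=\dbar u+\sqrt M\,v$ with
$$\tfrac12\|u\|^2+\|v\|^2\leq\int_\Omega\langle([\ii\Theta_{L,h},\Lambda]+M)^{-1}f,f\rangle\,dV_\omega,$$
provided the right-hand side is finite.
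\end{lemma}

We deduce the Bochner inequality for harmonic forms of a singular metric.

\begin{lemma}\label{lem:Bochner}
Let $(X,\omega)$ be compact K\"ahler and $\Omega\subset X$ an open set admitting a complete K\"ahler metric. Assume $\ii\Theta_{L,h}\geq\gamma-\kappa\omega$ near $\overline\Omega$, where $\gamma\geq0$ is smooth and $\kappa\geq0$. If $f$ is a $\dbar$-closed $L^2$ form of type $(n,k)$ on $\Omega$, $k\geq1$, which is orthogonal to $\Img\dbar$, then
$$\int_\Omega\langle[\gamma,\Lambda]f,f\rangle_h\,dV_\omega\leq k\kappa\|f\|_h^2.$$
\end{lemma}

\begin{proof}
Put $B=[\gamma,\Lambda]-k\kappa$, a bounded operator, and take $M>k\kappa$. By \cite[Theorem 2.3]{DPS01} there are metrics $h_i$ increasing to $h$, smooth outside analytic sets $Z_i$, with $\ii\Theta_{L,h_i}\geq\gamma-(\kappa+\eps_i)\omega$ on $\Omega$ and $\eps_i\to0$. The set $\Omega\setminus Z_i$ admits a complete K\"ahler metric \cite[Theorem 1.5]{Dem82}. For large $i$, Lemma~\ref{lem:solve} gives $f=\dbar u_i+\sqrt Mv_i$ with
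$$\tfrac12\|u_i\|^2_{h_i}+\|v_i\|^2_{h_i}\leq\int_\Omega\langle(B+M-k\eps_i)^{-1}f,f\rangle_h\,dV_\omega.$$
The equation extends across $Z_i$ by \cite[Lemma 6.9]{Dem82}. Take weak limits in each $L^2(h_{i_0})$ and let $i_0\to\infty$. We get $f=\dbar u+\sqrt Mv$ with $u,v\in L^2(h)$ and $\|v\|_h^2\leq\int\langle(B+M)^{-1}f,f\rangle_h$. Since $f\perp\dbar u$, we have $\|f\|_h^2\leq M\|v\|_h^2$. Hence
$$\int_\Omega\langle MB(B+M)^{-1}f,f\rangle_h\,dV_\omega\leq0,$$
and we let $M\to\infty$.
\end{proof}

\subsection{Nef currents and their numerical dimension}

Let $(Y,\omega_Y)$ be compact K\"ahler and $a$ a smooth closed real $(1,1)$-form. A quasi-psh function $\phi$ has \emph{analytic singularities} if locally $\phi=c\log\sum|g_i|^2+O(1)$, where $c\in\mathbb Q_{>0}$ and the $g_i$ generate a fixed coherent ideal. If moreover $a+\ddbar\phi\geq-\eps\omega_Y$, then on a log resolution $\mu:Y'\to Y$ we have
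\begin{equation}\label{eq:res}
\mu^*(a+\eps\omega_Y+\ddbar\phi)=R+[D],
\end{equation}
where $D$ is an effective $\mathbb Q$-divisor and $R\geq0$ has bounded local potentials. The class $P=\{R\}$ is nef \cite{Dem92}. Set
$$\Vol_l(\phi,\eps)=P^l\cdot\{\mu^*\omega_Y\}^{m-l}.$$
A product of nef classes does not decrease when a factor is replaced by a nef class exceeding it by a pseudo-effective one. So $\Vol_l(\phi,\eps)$ does not decrease when $\eps$ grows or $\phi$ becomes less singular.

The numerical dimension $\nd(\alpha)$ of a pseudo-effective class $\alpha=\{a\}$ is the largest $l$ for which there is a sequence of such pairs $(\phi_j,\eps_j)$ with $\eps_j\to0$ and $\inf_j\Vol_l(\phi_j,\eps_j)>0$; see \cite{Bou02,BDPP13}. For nef classes this is the previous definition.

\begin{definition}\label{def:nef}
Let $S=a+\ddbar\varphi$ with $\varphi$ quasi-psh. An \emph{approximation} of $S$ is a sequence $(\varphi_j,\eps_j)$ such that $\varphi_j$ has analytic singularities, $a+\ddbar\varphi_j\geq-\eps_j\omega_Y$, $0<\eps_j\to0$, and
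\begin{equation}\label{eq:close}
\text{for every }r>0,\quad e^{r|\varphi_j-\varphi|}\in L^1(Y)\ \text{ for all large }j.
\end{equation}
We say that $S$ is \emph{nef} if it has an approximation. Then $\nd(S)$ is the largest $l$ such that some approximation satisfies $\inf_j\Vol_l(\varphi_j,\eps_j)>0$.
\end{definition}

\begin{theorem}[\cite{Dem92}, see also \cite{Dem15}]\label{thm:reg}
Suppose $a+\ddbar\varphi\geq-\eps\omega_Y$ with $\eps\geq0$. There are functions $\varphi^{(k)}$ with analytic singularities such that $\varphi\leq\varphi^{(k)}+O(1)$ and $a+\ddbar\varphi^{(k)}\geq-(\eps+o(1))\omega_Y$ as $k\to\infty$. Locally $\varphi^{(k)}=\frac1k\log\sum|g_i|^2+O(1)$, where the $g_i$ generate $\cI(k\varphi)$. In particular $e^{k|\varphi^{(k)}-\varphi|}\in L^1(Y)$.
\end{theorem}

\begin{example}\label{ex}
(1) A closed positive current $T$ is nef by Theorem~\ref{thm:reg}. Cao's numerical dimension can be computed with the functions $\varphi^{(2^j)}$ \cite{Cao14,Dem15}, so it is at most $\nd(T)$. Thus Theorem~\ref{A} contains Theorem~\ref{thm:MQZ}(1).

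(2) A smooth form $a$ in a nef class $\alpha$ is nef, since we may take the $\varphi_j$ smooth. We have $\nd(a)=\nd(\alpha)$.

(3) Adding approximations shows that a sum of nef currents is nef, and that $\nd(S+S')\geq\max\{\nd(S),\nd(S')\}$.
\end{example}

We need two integrability theorems. The first is strong openness, in the form obtained from \cite{GZ15} by using finitely many local generators of $\cI(h)$.

\begin{theorem}[\cite{GZ15}]\label{thm:open}
Let $X$ be compact and $\chi$ quasi-psh on $X$. For all small $\eta>0$, every local section $f$ of $\cI(h)$ satisfies $|f|^2_he^{-\eta\chi}\in L^{1+\eta}_\loc$.
\end{theorem}

\begin{theorem}[Skoda; see {\cite[Chapter 8]{GZ17}}]\label{thm:Skoda}
For a compact K\"ahler manifold $(X,\omega)$ there are $c,C>0$ such that $\int e^{-cv}dV_\omega\leq C$ and $\int v\,dV_\omega\geq-C$ for all $\omega$-psh functions $v$ with $\sup v=0$.
\end{theorem}

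\subsection{Higher direct images}

Let $\pi:X\to Y$ be a holomorphic surjection from a compact K\"ahler manifold onto a reduced complex space. We say that a class in $H^k(X,\cF(h))$ has \emph{level $p$} if it is represented by a finite sum
\begin{equation}\label{eq:level}
b=\sum_I\pi^*\xi_I\wedge c_I,
\end{equation}
where the $\xi_I$ are smooth $(0,p)$-forms on $Y$ and $c_I\in\cA^{k-p}(X)$.

For semipositive metrics the next result goes back to Takegoshi \cite{Tak95}, Matsumura \cite{Mat16,Mat22} and Qing--Zhou (see \cite[\S2.3]{MQZ26}). We need it for metrics which are semipositive only locally over $Y$, so we give a proof along the same lines.

\begin{proposition}\label{prop:Leray}
Assume that near each point of $Y$ there is a smooth function $\rho$ with $\ii\Theta_{L,h}+\ddbar\pi^*\rho\geq0$. Then:
\begin{itemize}
\item[(1)] $R^q\pi_*\cF(h)=0$ for $q>n-m$;
\item[(2)] if $H^p(Y,R^q\pi_*\cF(h))\neq0$, then $H^{p+q}(X,\cF(h))$ contains a nonzero class of level $p$.
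\end{itemize}
\end{proposition}

\begin{proof}
Fix a K\"ahler form on $X$. For $W\subset Y$ open, let $\cH^q(W)$ consist of the $\dbar$-closed $f\in\cL^q(\pi^{-1}W)$ such that
\begin{itemize}
\item[(i)] $(\dbar\pi^*\chi\wedge\cdot)^*f=0$ almost everywhere, for every local smooth function $\chi$ on $W$;
\item[(ii)] $\int\langle f,\dbar v\rangle_h\,dV=0$ for every compactly supported $v\in\cL^{q-1}(\pi^{-1}W)$.
\end{itemize}
This defines a sheaf on $Y$. Given (i), condition (ii) is unchanged when $h$ is replaced by $he^{-\pi^*\chi}$ with $\chi$ smooth and real. We claim that $\cH^q\to R^q\pi_*\cF(h)$ is an isomorphism. This is clear for $q=0$, so let $q\geq1$.

If $f\in\cH^q(W)$ equals $\dbar v$, and $\chi\geq0$ has compact support in $W$, then
$$\int\pi^*\chi\,|f|_h^2\,dV=\int\langle f,\dbar(\pi^*\chi\, v)\rangle_h\,dV=0.$$
This proves injectivity.

For surjectivity, embed $Y$ near a given point into $\mathbb C^N$, with coordinates $w$ centered there. Let $W=\{|w|<r\}$ with $r$ small. Then $\Omega=\pi^{-1}W$ is holomorphically convex and admits a complete K\"ahler metric. A given germ of $R^q\pi_*\cF(h)$ is represented by a closed $L^2$ form $f_0$ on $\Omega$. Let $f$ be its projection to $(\Img\dbar)^\perp$ for the metric $he^{-\pi^*(\rho+|w|^2)}$, the weight being cut off away from $\overline W$. By (F2), $f$ has the same class as $f_0$. Lemma~\ref{lem:Bochner}, with $\gamma=\pi^*\ddbar|w|^2$ and $\kappa=0$, gives $(\pi^*d\bar w_j\wedge\cdot)^*f=0$ for all $j$. So (i) holds, and then so does (ii). The claim follows.

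At a general point of $X$, condition (i) says that $f$ involves only $n-m$ antiholomorphic directions. This gives (1).

For (2), take a finite Stein cover of $Y$. Consider the double complexes of \v Cech cochains with values in $\pi_*\cA^\bullet$, $\pi_*\cL^\bullet$ and $\cH^\bullet$, filtered by the \v Cech degree. By the claim and Cartan's Theorem B, the inclusions of the first and third into the second are isomorphisms on $E_1$-terms. The third has $\dbar=0$. Hence the first spectral sequence degenerates at $E_2^{p,q}=H^p(Y,R^q\pi_*\cF(h))$. If this group is nonzero, some nonzero class in $H^{p+q}(X,\cF(h))$ is represented by a total cocycle $c=\sum_{r\geq p}c^r$, where $c^r$ is an $r$-cochain with values in $\pi_*\cA^{p+q-r}$. With a partition of unity $\{\rho_i\}$, set
$$\Phi(c^r)=\sum_{i_0,\dots,i_r}\pi^*(\rho_{i_0}\dbar\rho_{i_1}\wedge\cdots\wedge\dbar\rho_{i_r})\wedge c^r_{i_0\dots i_r}.$$
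From $\sum\rho_i=1$ we get $\dbar\Phi(c^r)=\Phi(\check\delta c^r+(-1)^r\dbar c^r)$, where $\check\delta$ is the \v Cech differential. Thus $\Phi$ is a chain map, and it is a left inverse of the quasi-isomorphism from $\cA^\bullet(X)$ to the total complex. So $\Phi(c)$ represents the same class as $c$. It has the form \eqref{eq:level}.
\end{proof}

\begin{remark}\label{rem:mod}
Let $\tau:X'\to X$ be a modification of a compact manifold, with $X'$ K\"ahler. Then $\tau_*\cF(\tau^*h)=\cF(h)$ by \cite[Proposition 5.8]{Dem12}, and the higher direct images vanish by (1). Pull-back of forms is therefore a morphism $\cA^\bullet\to\tau_*\cL^\bullet$ of fine resolutions of $\cF(h)$. It induces isomorphisms $H^k(X,\cF(h))\cong H^k(X',\cF(\tau^*h))$.
\end{remark}

\section{Morse type inequality}\label{sec:morse}

Let $\beta$ be a K\"ahler form on a compact manifold $Y$, and $V=\int_Y\beta^m$. Let $\cP$ be the set of smooth functions $u$ with $\beta_u=\beta+\ddbar u>0$, and $\cP_0=\{u\in\cP:\sup u=0\}$. Put
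$$\MA(u)=\frac{\beta_u^m}{V},\qquad E(u)=\frac1{(m+1)V}\sum_{j=0}^m\int_Yu\,\beta_u^j\wedge\beta^{m-j}.$$
The energy $E$ is concave with derivative $\MA$, and $E(u+c)=E(u)+c$; see \cite{BBGZ13}. For $u\leq0$ we have $\int(-u)\MA(u)\leq-(m+1)E(u)$.

By the Aubin--Yau theorem \cite{Aub78,Yau78}, for every smooth positive volume form $\Xi$ there is $u\in\cP$ with $\MA(u)=e^u\Xi$. This $u$ maximizes $v\mapsto E(v)-\int e^v\Xi$ on $\cP$, because
$$E(v)-E(u)\leq\int(v-u)e^u\Xi\leq\int(e^v-e^u)\Xi.$$

The following lemma is a Moser--Trudinger inequality in the spirit of \cite{BB22,DGL21}. Its proof is a smooth version of the envelope argument of \cite{DGL21}. What matters for us is that $\delta$ depends only on $m$ and $K$. The upper bound itself may depend on $\beta$.

\begin{lemma}\label{lem:MT}
Let $\nu$ be a nonzero finite measure on $Y$ and $K\geq1$. Assume that $\sup_{v\in\cP_0}\int e^{-v/K}d\nu<\infty$, and put $\delta=1/(2(m+1)K^m)$. Then
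$$E(u)-\int_Ye^u\MA(0)+\delta\log\int_Ye^{-u}d\nu$$
is bounded above on $\cP$.
\end{lemma}

\begin{proof}
Let $u\in\cP_0$ and solve $\MA(v)=e^{v-Ku}\MA(u)$. At a maximum point of $v-Ku$ we have $\beta_v\leq\beta+K\ddbar u\leq K\beta_u$. Hence $e^{v-Ku}\leq K^m$ on $Y$, and
$$\log\int e^{-u}d\nu\leq C+\log\int e^{-v/K}d\nu\leq C'-\frac{\sup v}K,$$
with constants independent of $u$. Let $G=\{v-Ku\geq-1\}$. Then
$$1=\int e^{v-Ku}\MA(u)\leq e^{-1}+K^m\MA(u)(G),$$
so $\MA(u)(G)\geq1/(2K^m)$. On $G$ we have $-Ku\geq-1-\sup v$. Therefore
$$-1-\sup v\leq2K^{m+1}\int(-u)\MA(u)\leq-2(m+1)K^{m+1}E(u).$$
It follows that $E(u)+\delta\log\int e^{-u}d\nu\leq C''$ on $\cP_0$.

A general element of $\cP$ is $u+c$ with $u\in\cP_0$. By Jensen's inequality and Theorem~\ref{thm:Skoda}, $\int e^{u+c}\MA(0)\geq e^{c-C}$. So the expression in the lemma is at most $C''+(1-\delta)c-e^{c-C}$, which is bounded above in $c$.
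\end{proof}

\begin{theorem}\label{thm:key}
Let $\pi:(X,\omega)\to Y$ be a holomorphic surjection of compact K\"ahler manifolds. Let $\beta,\sigma$ be K\"ahler forms on $Y$, and suppose $\ii\Theta_{L,h}\geq\pi^*(\beta-\sigma)$. Let $1\leq p\leq m$. Suppose that a nonzero class in $H^k(X,\cF(h))$ is represented by a finite sum $b=\sum_I\pi^*\xi_I\wedge c_I$, where the $\xi_I$ are smooth $(0,p)$-forms and the $c_I$ are measurable $L$-valued $(n,k-p)$-forms with
\begin{equation}\label{eq:K}
\sup_{v\in\cP_0}\int_X|c_I|^2_{h,\omega}\,e^{-\pi^*v/K}dV_\omega<\infty
\end{equation}
for some $K\geq1$. Then
$$\int_Y\beta^m\leq C_nK^m\int_Y\beta^{m-p}\wedge\sigma^p,$$
where $C_n$ depends only on $n$.
\end{theorem}

\begin{proof}
\textbf{Step 1: The dual norms.}
For $u\in\cP$ and $t\geq1$, consider the metrics $h_u=he^{-\pi^*u}$ and $\omega_t=\omega+t\pi^*\sigma$. The associated $L^2$ norms $\|\cdot\|_{u,t}$ are all equivalent to one another.

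An $L^{-1}$-valued $(0,n-k)$-form $g$ defines a positive $(n-k,n-k)$-form $[g]=\ii^{(n-k)^2}\bar g\wedge g\,e^{\psi}$, where $h=e^{-\psi}$ locally. Put
$$Q_j(g)=[g]\wedge\frac{\pi^*\sigma^j}{j!}\wedge\frac{\omega^{k-j}}{(k-j)!}\geq0,\qquad\nu_{t,g}=\pi_*\sum_{j=0}^kt^jQ_j(g).$$
The norm of $g$ for $h_u^{-1}$ and $\omega_t$ is given by
\begin{equation}\label{eq:norm}
\|g\|^2_{u,t}=\int_Xe^{\pi^*u}[g]\wedge\frac{\omega_t^k}{k!}=\int_Ye^u\,d\nu_{t,g}.
\end{equation}
Let $\#$ be the conjugate-linear Hodge operator of $(h_u,\omega_t)$ on $L$-valued $(n,k)$-forms, so that $f'\wedge\#f=\langle f',f\rangle dV_{\omega_t}$. It is an isometry onto the $L^{-1}$-valued $(0,n-k)$-forms. Diagonalizing a real $(1,1)$-form $\gamma$ shows that
\begin{equation}\label{eq:curv}
\langle[\gamma,\Lambda_{\omega_t}]f,f\rangle\,dV_{\omega_t}=e^{\pi^*u}[\#f]\wedge\gamma\wedge\frac{\omega_t^{k-1}}{(k-1)!}.
\end{equation}

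Let $\cG$ be the space of $g$ of finite norm such that $\int f'\wedge g=0$ for all $f'\in\Img\dbar$. It does not depend on $(u,t)$, and it equals $\#(\Img\dbar)^\perp$. Put $\ell(g)=\int_Xb\wedge g$. Let $f_{u,t}$ be the projection of $b$ to $(\Img\dbar)^\perp$. It is $\dbar$-closed, and it is nonzero by (F2). For $g\in\cG$ we have $\ell(g)=\int f_{u,t}\wedge g$. Hence $\ell\not\equiv0$ on $\cG$, and $\ell(g)$ is unchanged when $g$ is replaced by its orthogonal projection to the line $\mathbb C\,\#f_{u,t}$.

Since $\omega_t\geq t\pi^*\sigma$, we have $|\pi^*\xi_I|^2_{\omega_t}\leq Ct^{-p}$. Together with (F1) this gives $\|b\|^2_{u,t}\leq t^{-p}\int e^{-u}d\nu$, where $\nu$ is a constant multiple of $\pi_*\sum_I|c_I|^2_{h,\omega}dV_\omega$. Thus
\begin{equation}\label{eq:CS}
t^p|\ell(g)|^2\leq\|g\|^2_{u,t}\int_Ye^{-u}d\nu .
\end{equation}

\textbf{Step 2: A maximizing sequence.}
Let $\delta$ be as in Lemma~\ref{lem:MT}. For $u\in\cP$, $t\geq1$ and $g\in\cG$ with $\ell(g)\neq0$, define
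$$\cD(u,t,g)=E(u)-\int_Ye^u\MA(0)+\delta\Big(\log\big(t^p|\ell(g)|^2\big)-\|g\|^2_{u,t}\Big).$$
By \eqref{eq:CS}, the inequality $\log x\leq x$, and Lemma~\ref{lem:MT}, $\cD$ is bounded above. We construct a maximizing sequence $(u_i,t_i,g_i)$ such that:
\begin{itemize}
\item[(a)] $\MA(u_i)(G)\geq\delta\int_Ge^{u_i}d\nu_{t_i,g_i}-o(1)$, uniformly over Borel sets $G\subset Y$;
\item[(b)] $x_i:=\|g_i\|^2_{u_i,t_i}\to1$;
\item[(c)] $g_i$ is a multiple of $\#f_{u_i,t_i}$;
\item[(d)] $y_i:=\|g_i\|^2_{u_i,2t_i}\geq2^p-o(1)$.
\end{itemize}

Start from any maximizing sequence $(u_i^0,t_i,g_i)$. The measure $\nu_{t_i,g_i}$ has an $L^1$ density, since $\pi$ is a submersion almost everywhere. Choose a smooth positive volume form $\Xi_i$ whose distance to it in total variation is at most $i^{-1}\exp(-\max\{0,\sup u_i^0\})$. Solve
$$\MA(u_i)=e^{u_i}\big(\MA(0)+\delta\,\Xi_i\big).$$
Then $\int e^{u_i}\MA(0)\leq1$, so $\sup u_i$ is bounded above independently of $i$. Consequently, replacing $\nu_{t_i,g_i}$ by $\Xi_i$ changes the integrals of $e^{u_i}$ and $e^{u_i^0}$ over any set by $O(1/i)$. This gives (a). By \eqref{eq:norm} and the maximizing property of $u_i$, it also gives $\cD(u_i,t_i,g_i)\geq\cD(u_i^0,t_i,g_i)-O(1/i)$. So the new sequence is still maximizing.

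Along a maximizing sequence, no change of the variables can increase $\cD$ by more than $o(1)$. Replacing $g_i$ by $g_i/\sqrt{x_i}$ increases it by $\delta(x_i-1-\log x_i)$, which gives (b).

Replacing $g_i$ by its projection $g_i'$ to $\mathbb C\,\#f_{u_i,t_i}$ increases $\cD$ by $\delta\|g_i-g_i'\|^2_{u_i,t_i}$. So this norm tends to $0$. By the Cauchy--Schwarz inequality, $e^{u_i}(\nu_{t_i,g_i}-\nu_{t_i,g_i'})$ tends to $0$ in total variation. We may therefore replace $g_i$ by $g_i'$, keeping (a) and (b) and obtaining (c).

Finally, passing to $(u_i,2t_i,g_i/\sqrt{y_i})$ changes $\cD$ by $\delta(\log(2^p/y_i)+x_i-1)$. This gives (d).

\textbf{Step 3: The Bochner inequality.}
Let $0<\lambda_1\leq\dots\leq\lambda_m$ be the eigenvalues of $\beta_{u_i}$ with respect to $\sigma$, and put
$$\nu_i^+=e^{u_i}\,\pi_*\sum_{j\geq p}t_i^jQ_j(g_i)\leq e^{u_i}\nu_{t_i,g_i}.$$
By \eqref{eq:norm}, $y_i\leq2^{p-1}x_i+2^k\nu_i^+(Y)$. So (b) and (d) imply
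\begin{equation}\label{eq:mass}
\nu_i^+(Y)\geq2^{p-1-k}-o(1)\geq2^{-n}-o(1).
\end{equation}

The curvature of $h_{u_i}$ is at least $\pi^*\beta_{u_i}-t_i^{-1}\omega_{t_i}$. By (c), Lemma~\ref{lem:Bochner} and \eqref{eq:curv},
$$t_i\int_Xe^{\pi^*u_i}[g_i]\wedge\pi^*\beta_{u_i}\wedge\frac{\omega_{t_i}^{k-1}}{(k-1)!}\leq kx_i.$$
The left-hand side is the sum, over $1\leq j\leq k$, of the nonnegative terms
$$t_i^j\int_Xe^{\pi^*u_i}[g_i]\wedge\pi^*\Big(\beta_{u_i}\wedge\frac{\sigma^{j-1}}{(j-1)!}\Big)\wedge\frac{\omega^{k-j}}{(k-j)!}.$$
In a frame diagonalizing $\beta_{u_i}$ and $\sigma$, the coefficients of $\beta_{u_i}\wedge\sigma^{j-1}/(j-1)!$ are the sums of $j$ of the eigenvalues. For $j\geq p$ each such sum is at least $\lambda_p$. So this form dominates $\lambda_p\sigma^j/j!$ in the sense of strongly positive forms. We conclude that
\begin{equation}\label{eq:mean}
\int_Y\lambda_p\,d\nu_i^+\leq n+o(1).
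\end{equation}

\textbf{Step 4: Comparison of volumes.}
Let $M=2^{n+1}n$ and $G_i=\{\lambda_p\leq M\}$. By \eqref{eq:mass} and \eqref{eq:mean}, $\nu_i^+(G_i)\geq2^{-n-1}-o(1)$. Hence (a) gives
$$\MA(u_i)(G_i)\geq2^{-n-1}\delta-o(1).$$
On $G_i$ we have $\lambda_1\cdots\lambda_m\leq M^p\lambda_{p+1}\cdots\lambda_m$, so that $\beta_{u_i}^m\leq\binom mpM^p\beta_{u_i}^{m-p}\wedge\sigma^p$ there. Therefore
$$\MA(u_i)(G_i)\leq\binom mp\frac{M^p}V\int_Y\beta^{m-p}\wedge\sigma^p.$$
Letting $i\to\infty$ and inserting the value of $\delta$ proves the theorem.
\end{proof}

\begin{remark}\label{rem:conj}
Conjecture~\ref{conj} follows at once. Let $L$ be nef and $H^p(X,K_X\otimes L)\neq0$ with $p\geq1$. For $0<\eps\leq1$, take $\pi=\mathrm{id}$, $k=p$, $\sigma=\eps\omega$, a K\"ahler form $\beta\in c_1(L)+\eps\{\omega\}$, and a smooth metric with curvature $\beta-\sigma$. Any smooth $(n,p)$-form can be written as $\sum\xi_I\wedge c_I$ with $c_I$ smooth. After adding one smooth function, depending on $\eps$, all elements of $\cP$ become $A\omega$-psh with $A$ independent of $\eps$. So by Theorem~\ref{thm:Skoda}, \eqref{eq:K} holds with $K$ independent of $\eps$. We obtain $(c_1(L)+\eps\{\omega\})^n=O(\eps^p)$. The left-hand side is at least a positive multiple of $\eps^{n-\nd(L)}$, so $p\leq n-\nd(L)$.
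\end{remark}

\section{Kawamata--Viehweg type theorems}\label{sec:KV}

We first show that approximations preserve multiplier ideals after pull-back, with a uniform margin of integrability. This is a variant of \cite[Lemma 4.1]{MQZ26}.

\begin{lemma}\label{lem:ideal}
Let $\pi:X\to Y$ be a holomorphic surjection of compact K\"ahler manifolds, and $h_0$ a singular metric on $L$. Let $\varphi,\varphi_j\leq0$ be quasi-psh functions on $Y$ satisfying \eqref{eq:close}. Put
$$h=h_0e^{-\pi^*\varphi},\qquad h_{s,j}=h_0e^{-(1+s)\pi^*\varphi_j}.$$
There is $\eta\in(0,1)$ such that, for $0<s\leq\eta$ and $j\geq j(s)$, we have $\cI(h_{s,j})=\cI(h)$, and $|f|^2_{h_{s,j}}\in L^{1+\eta}_\loc$ for all local sections $f$ of $\cI(h)$.
\end{lemma}

\begin{proof}
The function $J=\pi^*\omega_Y^m\wedge\omega_X^{n-m}/\omega_X^n$ is locally comparable to the sum of the squared moduli of the Jacobian minors of $\pi$. So $J^{-c/(1-c)}\in L^1$ for some $c\in(0,1)$. The general fibres have constant volume, so $J\,\pi^*G\in L^1(X)$ whenever $0\leq G\in L^1(Y)$. By H\"older's inequality, $(\pi^*G)^c\in L^1(X)$. Hence \eqref{eq:close} also holds for the pull-backs to $X$.

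By Theorem~\ref{thm:open}, choose $\eta<1/2$ such that $|f|^2_he^{-2\eta\pi^*\varphi}\in L^{1+2\eta}_\loc$ for $f\in\cI(h)$, and $|f|^2_{h_0}\in L^{1+\eta}_\loc$ for $f\in\cI(h_0)$. For $f\in\cI(h)$ and $s\leq\eta$,
$$|f|^2_{h_{s,j}}\leq|f|^2_he^{-2\eta\pi^*\varphi}\,e^{2\pi^*|\varphi_j-\varphi|}.$$
For large $j$ this lies in $L^{1+\eta}_\loc$, by H\"older's inequality.

Conversely, let $f\in\cI(h_{s,j})\subset\cI(h_0)$. Convexity of the exponential gives
$$e^{-\varphi}\leq e^{-(1+s)\varphi_j}+e^{\frac{1+s}s(\varphi_j-\varphi)},$$
and hence $|f|^2_h\leq|f|^2_{h_{s,j}}+|f|^2_{h_0}e^{\frac{1+s}s\pi^*(\varphi_j-\varphi)}$. The last term is locally integrable once $j\geq j(s)$, again by H\"older's inequality.
\end{proof}

\begin{theorem}[=Theorem \ref{A}]\label{A'}
Let $\pi:X\to Y$ be a holomorphic surjection of compact K\"ahler manifolds, $S$ a nef current on $Y$, and $\ii\Theta_{L,h}\geq\pi^*S$. Let $p\geq m-\nd(S)+1$. Then every class of level $p$ in $H^k(X,\cF(h))$ is zero, and $H^p(Y,R^q\pi_*\cF(h))=0$ for all $q\geq0$.
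\end{theorem}

\begin{proof}
The current $S$ is bounded below by a multiple of $-\omega_Y$, so Proposition~\ref{prop:Leray} applies. It is thus enough to prove the first assertion. Suppose that a form $b$ as in \eqref{eq:level} has nonzero class, with $p\geq1$. Then $p\leq m$. We must show that $p\leq m-l$, where $l=\nd(S)$.

\textbf{Step 1: Choice of the approximation.}
Write $S=a+\ddbar\varphi$, and take an approximation with $\Vol_l(\varphi_j,\eps_j)\geq c_0>0$. Normalize $\varphi,\varphi_j\leq0$. The metric $h_0=he^{\pi^*\varphi}$ satisfies $\ii\Theta_{L,h_0}\geq\pi^*a$, so it has quasi-psh weights. Choose $\omega_X\geq\pi^*\omega_Y$, and $A\geq1$ with $-A\omega_Y\leq a\leq A\omega_Y$. Let $\eta$ be given by Lemma~\ref{lem:ideal}.

Fix $0<s\leq\eta$, and then $j\geq j(s)$ with $\eps_j\leq s$. Put $\eps=(A+3)s$ and $A_1=2A+4$. Let $\mu:Y'\to Y$, $R$, $D$ and $P$ be as in \eqref{eq:res} for the pair $(\varphi_j,\eps_j)$. Consider the class
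\begin{align*}
N&=\mu^*\{a+\eps\omega_Y\}-(1+s)\{D\}\\
&=(1+s)P+\mu^*\{\eps\omega_Y-sa-(1+s)\eps_j\omega_Y\}.
\end{align*}
The form in the last bracket is at least $s\omega_Y$. So $N$ and $N-P-s\{\mu^*\omega_Y\}$ are nef. Also $(A_1-1)\{\mu^*\omega_Y\}-N$ is pseudo-effective. Therefore
\begin{equation}\label{eq:N}
N^m\geq c_0s^{m-l},\qquad N^{m-p}\cdot\{\mu^*\omega_Y\}^p\leq A_1^{m-p}\int_Y\omega_Y^m.
\end{equation}

\textbf{Step 2: Passing to modifications.}
Since $\{\mu^*\omega_Y\}$ is big, there is a K\"ahler form $\omega'$ on $Y'$ with $\{\mu^*\omega_Y-\omega'\}$ pseudo-effective. For $0<\zeta\leq1$, let $\beta$ be a K\"ahler form in $N+\zeta\{\omega'\}$, and put $\sigma=\eps\mu^*\omega_Y+\zeta\omega'$. There is a quasi-psh function $\phi'$ on $Y'$ with
$$\mu^*a+\ddbar\phi'=\beta-\sigma+(1+s)[D].$$
The difference $\phi'-(1+s)\mu^*\varphi_j$ is bounded, because $R$ has bounded potentials.

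By Hironaka's theorem there are a modification $\tau:X'\to X$, with $X'$ K\"ahler, and a holomorphic map $\pi':X'\to Y'$ such that $\mu\circ\pi'=\pi\circ\tau$. The metric $h'=\tau^*h_0\,e^{-\pi'^*\phi'}$ on $\tau^*L$ is comparable to $\tau^*h_{s,j}$, and its curvature is at least $\pi'^*(\beta-\sigma)$. Since $\cI(h_{s,j})=\cI(h)$, Remark~\ref{rem:mod} shows that
$$\tau^*b=\sum_I\pi'^*(\mu^*\xi_I)\wedge\tau^*c_I$$
has nonzero class in $H^k(X',\cF(h'))$.

\textbf{Step 3: A uniform exponent $K$.}
In this step, constants $C$ may depend on $s$, $j$ and $\zeta$, but not on $v$. The class $\{A_1\mu^*\omega_Y-\beta\}$ is pseudo-effective. Choose a quasi-psh function $w\leq0$ on $Y'$ with $A_1\mu^*\omega_Y-\beta+\ddbar w\geq0$.

Let $v$ be a smooth $\beta$-psh function with $\sup v=0$. Then $v+w=\mu^*\tilde v$ for an $A_1\omega_Y$-psh function $\tilde v\leq0$ on $Y$. The mean of $v$ is bounded below by Theorem~\ref{thm:Skoda}, so $\sup\tilde v\geq-C$. Take a K\"ahler form $\omega_{X'}\geq\tau^*\omega_X$. By (F1) and H\"older's inequality,
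\begin{align*}
\int_{X'}|\tau^*c_I|^2_{h'}\,e^{-\pi'^*v/K}dV_{\omega_{X'}}
&\leq C\int_X|c_I|^2_{h_{s,j}}e^{-\pi^*\tilde v/K}dV_{\omega_X}\\
&\leq C\,\big\||c_I|^2_{h_{s,j}}\big\|_{L^{1+\eta}}\Big(\int_Xe^{-\frac{1+\eta}{\eta K}\pi^*\tilde v}dV_{\omega_X}\Big)^{\frac\eta{1+\eta}}.
\end{align*}
The $L^{1+\eta}$ norm is finite by Lemma~\ref{lem:ideal}, since $c_I\in\cA^{k-p}(X)$. The function $\pi^*\tilde v$ is $A_1\omega_X$-psh. Let $c$ be the exponent of Theorem~\ref{thm:Skoda} for $A_1\omega_X$. Then \eqref{eq:K} holds with $K=\max\{1,(1+\eta)/(\eta c)\}$. This number does not depend on $s$, $j$ or $\zeta$.

\textbf{Step 4: Conclusion.}
Apply Theorem~\ref{thm:key} to $\pi'$ and let $\zeta\to0$. We get
$$N^m\leq C_nK^m\eps^p\,N^{m-p}\cdot\{\mu^*\omega_Y\}^p.$$
By \eqref{eq:N}, $c_0s^{m-l}\leq C's^p$ with $C'$ independent of $s$. Letting $s\to0$ gives $p\leq m-l$.
\end{proof}

\begin{theorem}[=Theorem \ref{B}]\label{B'}
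Let $\pi$ be as above, $\alpha$ a nef class on $Y$, and $\theta+\ddbar\psi$ a positive current in $c_1(L)-\pi^*\alpha$. Then $H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(\psi)))=0$ for $p\geq m-\nd(\alpha)+1$ and $q\geq0$.
\end{theorem}

\begin{proof}
Choose a smooth form $a\in\alpha$ and a smooth metric $h_\infty$ with curvature $\pi^*a+\theta$. Apply Theorem~\ref{A'} to $h=h_\infty e^{-\psi}$ and $S=a$, using Example~\ref{ex}(2).
\end{proof}

For pseudo-effective classes we use a lemma of Darvas, Di Nezza and Lu. In it, $\operatorname{mass}(u)$ denotes the total mass of the non-pluripolar product $\langle(\omega_1+\ddbar u)^m\rangle$ of \cite{BEGZ10}.

\begin{lemma}[{\cite[Lemma 4.3]{DDL21}}]\label{lem:DDL}
Let $\omega_1$ be a K\"ahler form on $Y$, and let $u\leq v$ be $\omega_1$-psh with $\operatorname{mass}(u)>0$. If $r>1$ and $r^m\operatorname{mass}(u)>(r^m-1)\operatorname{mass}(v)$, there is an $\omega_1$-psh function $\chi$ with $\chi+(r-1)v\leq ru$.
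\end{lemma}

\begin{theorem}[=Theorem \ref{C}]\label{C'}
Let $\pi$ be as above, $\alpha=\{a\}$ a pseudo-effective class on $Y$, and $\theta+\ddbar\psi$ a positive current in $c_1(L)-\pi^*\alpha$. There is a nef current $S=a+\ddbar\varphi$ with $\nd(S)=\nd(\alpha)$ and $\cJ(\psi,\alpha)=\cI(\psi+\pi^*\varphi)$. Consequently $H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cJ(\psi,\alpha)))=0$ for $p\geq m-\nd(\alpha)+1$ and $q\geq0$.
\end{theorem}

\begin{proof}
\textbf{Step 1: Construction of $\varphi$.}
Take $A\geq2$ such that $\omega_1=a+A\omega_Y$ is K\"ahler. The functions $V_\eps\leq0$ decrease as $\eps$ decreases. For $\eps\leq1$ we have $\omega_1+\ddbar V_\eps\geq\omega_Y$, so $\operatorname{mass}(V_\eps)$ lies between $\int\omega_Y^m$ and $\int\omega_1^m$. Choose $e_j\downarrow0$, $j\geq1$, along which these masses converge so fast that Lemma~\ref{lem:DDL} applies to $u=V_{e_{j+1}}$, $v=V_{e_j}$ and $r=2^j$. We obtain $\omega_1$-psh functions $\chi_j$ with $\sup\chi_j=0$ and
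$$V_{e_{j+1}}\geq V_{e_j}+2^{-j}\chi_j-O(1).$$
Here and below the bounded terms may depend on $j$.

By Theorem~\ref{thm:Skoda}, the series $R_j=\sum_{i\geq j}2^{-i}\chi_i$ converges in $L^1$ to a $2^{1-j}\omega_1$-psh function, and for each $r>0$ we have $e^{-rR_j}\in L^1$ for large $j$. The functions $W_j=V_{e_j}+R_j\leq0$ are $2\omega_1$-psh and satisfy $W_{j+1}\geq W_j-O(1)$. Hence
$$\varphi=\log\sum_{j\geq1}2^{-j}e^{W_j}\leq0$$
is $2\omega_1$-psh. For $i\geq j$ we have $W_i\leq V_{e_j}$, and for $i<j$ we have $W_i\leq V_{e_j}+O(1)$. So
$$V_{e_j}+R_j-O(1)\leq\varphi\leq V_{e_j}+O(1)\quad\text{for every }j.$$
By monotonicity in $\eps$, it follows that
\begin{equation}\label{eq:V}
\text{for every }r>0,\quad e^{r|V_\eps-\varphi|}\in L^1(Y)\ \text{ for all small }\eps.
\end{equation}

\textbf{Step 2: The numerical dimension.}
Let $l=\nd(\alpha)$. Take pairs $(\phi_j,\eps_j)$ with $0<\eps_j\to0$ and $\inf\Vol_l(\phi_j,\eps_j)>0$. Put $\varphi_j=V_{\eps_j}^{(k_j)}$ as in Theorem~\ref{thm:reg}, with $k_j\geq j$ so large that $a+\ddbar\varphi_j\geq-2\eps_j\omega_Y$. By \eqref{eq:V} and the Cauchy--Schwarz inequality, $(\varphi_j,2\eps_j)$ is an approximation of $S=a+\ddbar\varphi$. Moreover $\phi_j\leq V_{\eps_j}+O(1)\leq\varphi_j+O(1)$, so $\Vol_l(\varphi_j,2\eps_j)\geq\Vol_l(\phi_j,\eps_j)$. Thus $S$ is nef and $\nd(S)\geq l$. The reverse inequality holds by definition.

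\textbf{Step 3: The ideal.}
Let $h_0=h_\infty e^{-\psi}$, where $h_\infty$ has curvature $\pi^*a+\theta$. By \eqref{eq:V} and Lemma~\ref{lem:ideal}, for all small $s>0$ we have
$$\cI(\psi+(1+s)\pi^*V_\eps)=\cI(\psi+\pi^*\varphi)$$
once $\eps$ is small enough. The left-hand side decreases as $\eps\downarrow0$ and increases as $s\downarrow0$. Hence $\cJ(\psi,\alpha)=\cI(\psi+\pi^*\varphi)$. Theorem~\ref{A'}, applied to $h_0e^{-\pi^*\varphi}$, finishes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
(1) The range of $p$ cannot be enlarged. Let $T$ and $T'$ be tori of dimensions $m-l$ and $q$. Take $Y=\mathbb P^l\times T$, $X=Y\times T'$, and let $L$ be the pull-back of $\cO_{\mathbb P^l}(l+1)$. The corresponding class on $Y$ has numerical dimension $l$, while $H^{m-l}(Y,R^q\pi_*(K_X\otimes L))=H^{m-l}(Y,\cO_Y)\neq0$.

(2) In Theorem~\ref{B} it is not enough that $c_1(L)-\pi^*\alpha$ be nef, even if $X$ is projective and $\alpha$ is ample. Let $Y=\mathbb P^2$, with coordinates $x_i$, and let $T$ be an abelian threefold. Let $\xi_0,\xi_1,\xi_2$ be a basis of $W=H^1(T,\cO_T)$. The class $e=\sum x_i\otimes\xi_i$ defines an extension $0\to\cO(1)\to\mathcal E\to\cO\to0$ on $Y\times T$. The bundle $\mathcal E$ is nef, being an extension of nef bundles.

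Let $X=\mathbb P(\mathcal E)$, $L=\cO_{\mathbb P(\mathcal E)}(3)\otimes\pi^*\cO(1)$ and $\alpha=c_1(\cO(1))$. The direct image of $K_X\otimes L$ on $Y\times T$ is $\mathcal E(-1)$, and the higher ones vanish. The connecting maps of its direct images on $Y$ are the Koszul maps $e\wedge:\Lambda^iW\otimes\cO(-1)\to\Lambda^{i+1}W\otimes\cO$. The cokernel for $i=1$ is $\cO(1)$, and the kernel for $i=2$ is $\Omega^1_Y$. So there is an exact sequence
$$0\to\cO(1)\to R^2\pi_*(K_X\otimes L)\to\Omega^1_Y\to0.$$
Hence $H^1(Y,R^2\pi_*(K_X\otimes L))\neq0$, although $\nd(\alpha)=\dim Y$.
\end{remark}

\section{Singular and non-K\"ahler case}\label{sec:sing}

On a complex space, a quasi-psh function is locally the sum of a psh function and a smooth function. Currents with such local potentials are pulled back by pulling back the potentials.

\begin{theorem}[=Theorem \ref{D}]\label{D'}
Let $\pi:X\to Y$ be a holomorphic surjection from a compact manifold in the Fujiki class onto a reduced complex space. Let $\mu:Y'\to Y$ be a modification with $Y'$ a K\"ahler manifold, and $S$ a current on $Y$ with local quasi-psh potentials such that $\mu^*S$ is nef. If $\ii\Theta_{L,h}\geq\pi^*S$, then $H^p(Y,R^q\pi_*\cF(h))=0$ for $p\geq m-\nd(\mu^*S)+1$ and $q\geq0$.
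\end{theorem}

\begin{proof}
Choose a modification $\tau:X'\to X$, with $X'$ K\"ahler, such that $\pi\circ\tau=\mu\circ\pi'$ for a holomorphic map $\pi':X'\to Y'$. By Remark~\ref{rem:mod}, $R^q\pi_*\cF(h)=R^q(\pi\circ\tau)_*\cF(\tau^*h)$. So we may assume $X=X'$.

Since $S$ has local quasi-psh potentials, Proposition~\ref{prop:Leray} applies to $\pi$. If $H^p(Y,R^q\pi_*\cF(h))\neq0$, there is a nonzero class of level $p$ with respect to $\pi$. Smooth forms on $Y$ pull back to smooth forms on $Y'$, so this class also has level $p$ with respect to $\pi'$. Theorem~\ref{A'}, applied to $\pi'$ and $\mu^*S$, gives $p\leq m-\nd(\mu^*S)$.
\end{proof}

In the last statement, nefness and numerical dimension are computed on a K\"ahler resolution $\pi:X\to Y$.

\begin{corollary}\label{cor:klt}
Let $Y$ be a normal compact K\"ahler space of dimension $m$, and $H$ a line bundle on $Y$.
\begin{itemize}
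\item[(1)] If $H$ is nef, then $H^p(Y,\pi_*K_X\otimes H)=0$ for $p\geq m-\nd(H)+1$. If $Y$ has rational singularities, $\pi_*K_X$ is its dualizing sheaf.
\item[(2)] If $(Y,\Delta)$ is a klt pair with $\Delta$ an effective $\mathbb Q$-divisor, and $\alpha=c_1(H)-c_1(K_Y+\Delta)$ is nef, then $H^p(Y,H)=0$ for $p\geq m-\nd(\alpha)+1$.
\end{itemize}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{D'} with $q=0$, $L=\pi^*H$, and $S$ the curvature of a smooth metric on $H$.

For (2), take $\pi$ to be a log resolution and write $K_X+\Delta_X=\pi^*(K_Y+\Delta)$. Put $L=\pi^*H\otimes K_X^{-1}\otimes\cO(-\lfloor\Delta_X\rfloor)$. Let $S\in\alpha$ be the curvature of a smooth metric on the $\mathbb Q$-line bundle $H-K_Y-\Delta$. Then $L$ carries a metric $h$ with curvature $\pi^*S+[\Delta_X-\lfloor\Delta_X\rfloor]$, and $\cI(h)=\cO_X$. The divisor $-\lfloor\Delta_X\rfloor$ is effective and exceptional, so $\pi_*(K_X\otimes L)=H$. Theorem~\ref{D'} with $q=0$ gives the result.
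\end{proof}

\end{document}
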